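# Central limit theorems for the travelling salesman problem and other optimization problems on $\mathbb R^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper proves the central limit theorem for the length of the shortest tour through $n$ independent random sites in the unit square. For every sampling density bounded above and away from zero, the centered length converges to a nondegenerate normal law, whose variance is an explicit function of the density. The same result holds for the minimal matching and the Steiner tree. For tours, asymptotic normality holds under every atomless sampling law. The proofs replace the optimal length by a sum over independent blocks. The error is controlled by a new variance inequality for functions that have bounded differences at many scales at once. As an application, we obtain central limit theorems for the two-dimensional Edwards–Anderson spin glass at every temperature, including zero, and for eigenvalue counts of the two-dimensional Anderson model at every energy.

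*Keywords:* blocking, Euclidean matching, spin glass, stochastic sampling design, travelling salesman problem.
*MSC2020:* 60F05, 60D05, 90C27, 82B44.

## 1. Introduction

Our aim is to find the limiting distribution of $L_n$, the length of the shortest closed tour through $n$ independent random sites in $[0,1]^2$. Beardwood, Halton and Hammersley (1959) showed that $L_n/\sqrt n$ converges to a constant, and for uniform sites the fluctuations of $L_n$ are known to be of order one. Whether they are asymptotically normal is a long-standing question; see Steele (1997) and Yukich (1998). The difficulty is that moving one site may rearrange the whole optimal tour. No decay of dependence between distant parts of the tour is known, and our argument needs none.

We make three contributions. First, for a class of functionals that contains the shortest tour, the minimal matching and the Steiner tree, we (i) prove asymptotic normality, (ii) show that the variance has a positive limit, and (iii) determine how this limit depends on the sampling density. Second, we improve the Efron–Stein inequality by the optimal factor $1/\log m$ for functions whose differences obey a perimeter bound at $m$ nested scales. Third, we deduce a central limit theorem for functionals of i.i.d. variables on $\mathbb Z^2$ that are additive up to a boundary term. All results are planar, and we prove nothing for $d\ge3$.

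### Connections to the literature

For the shortest tour, Steele (1981) bounded the variance, Rhee and Talagrand (1989) proved Gaussian tail bounds, and Rhee (1991) and Chatterjee (2019a) bounded the fluctuations from below. For planar matching, the concentration bounds known to us lose logarithmic factors (see Yukich, 1998). Central limit theorems are available for the minimal spanning tree (Alexander, 1996; Kesten and Lee, 1996), for stabilizing functionals (Penrose and Yukich, 2001), and for the random field Ising model (Chatterjee, 2019b). These rest on a locality property that has not been established for tours, matchings or Steiner trees. Recent limit theorems for random fields, such as Bonnerjee and Karmakar (2026) and McAuley (2026), also assume a form of locality. Wehr and Aizenman (1990) found the order of the variance for general extensive functionals. We know of no earlier proof of a limit law for the three problems above.

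Our plan comes from Kurisu and Matsuda (2022), who study local polynomial estimators under the stochastic sampling design of Lahiri (2003). Following Bernstein's method, they replace their statistic by a sum over independent blocks, each containing a random number of sites. They show that the remainder has negligible variance and then apply Lyapunov's theorem. For a linear statistic, the remainder is small because it involves a small part of the region. For a tour cut into $k^2$ blocks, each block causes an error of order $1/k$, so the usual estimate gives a remainder with variance of order one. This is as large as the variance of $L_n$ itself.

Theorem 3.1 closes this gap. Its proof plays a perimeter bound against a Gaussian tail, an idea due to Imry and Ma (1975) and Aizenman and Wehr (1990). Quantitative versions for spin systems appear in Chatterjee (2018) and Dario, Harel and Peled (2024). We also borrow the patching argument of Karp (1977) and a variant of the boundary functionals of Redmond and Yukich (1994). Our encoding of parities by edge variables is suggested by the correspondence between matchings and planar spin glasses (Bieche et al., 1980).

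Section 2 gives the assumptions, and Section 3 states the block approximation. Section 4 contains the limit theorems for random sites, and Section 5 those for lattice models. Proofs are in the appendices.

### 1.1. Notation

Let $Q=[0,1]^2$, and let $\mathcal G_k$ be its partition into $k^2$ squares of side $1/k$. Rectangles are closed and axis-parallel. Point configurations are finite multisets. We write $|A|$ for the size of $A$, $A+W$ for the union with multiplicities, and $jc$ for $j$ copies of the point $c$. The symbol $\equiv$ denotes congruence modulo 2. We write $\operatorname{sd}$ for standard deviation and $d_{BL}$ for the bounded Lipschitz distance between laws. The constant $C$ may change from line to line.

## 2. Settings

### 2.1. Model

Let $F\ge0$ be a function of finite multisets in $\mathbb R^2$, with $F(\emptyset)=0$.

**Assumption 2.1.** There is a constant $K$ such that:

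1. $F$ is translation invariant, and dilating $A$ by $t>0$ multiplies $F(A)$ by $t$.
2. Moving one point by a distance $r$ changes $F$ by at most $Kr$.
3. $F(A+2c)=F(A)$ whenever $c\in A$.
4. $F(A)\le K\operatorname{diam}b$ whenever $A$ lies on the boundary of a rectangle $b$.

Our three examples are the length of the shortest closed walk through $A$ (*tour*), of the shortest connected union of segments containing $A$ (*Steiner tree*), and of the shortest pairing of $A$ that leaves at most one point unpaired (*matching*).

### 2.2. Sampling design

Let $X_1,X_2,\dots$ be i.i.d. with law $\mu$ on $Q$, and put $L_n=F(\{X_1,\dots,X_n\})$.

**Assumption 2.2.** The law $\mu$ has a measurable density $g$ with $0<g_0\le g\le g_1<\infty$ on $Q$.

### 2.3. Dependence structure

In place of a mixing condition, we require that the inside and the outside of a rectangle interact only through a term of the order of its perimeter.

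**Assumption 2.3.** For every rectangle $b$, point $c\in\partial b$, multiset $A\subset b$, and multiset $W$ disjoint from the interior of $b$,
$$\big|F(A+W)-F(A)-F(W+|A|c)\big|\le K\operatorname{diam}b. \tag{2.1}$$

Appendix B verifies Assumptions 2.1 and 2.3 for the three examples.

## 3. Approximation by independent blocks

Attach independent random elements $\omega_a$ to the squares $a\in\mathcal G_{k2^m}$, which we call *cells*. For a square-integrable function $D$ of these elements and a union of cells $b$, put
$$\Delta_bD=D-E[D\mid \omega_a,\ a\not\subset b].$$

**Theorem 3.1 (Bounded differences at many scales).** Let $k\ge1$, $m\ge2$, $M>0$ and $s_i=1/(k2^i)$. Suppose that
$$\sum_{b\in\mathcal G_{k2^i}}E\big(|\Delta_bD|-Ms_i\big)_+^2\le \frac{M^2}{m},\qquad i=0,\dots,m. \tag{3.1}$$
Then $\operatorname{Var}D\le CM^2/\log m$, where $C$ is universal.

Condition (3.1) holds if changing the variables in any one square of side $s_i$ changes $D$ by at most $Ms_i$. Applied at a single scale, the Efron–Stein inequality then gives only $\operatorname{Var}D\le M^2$.

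**Remark 3.1 (Optimality).** Take $k=1$ and put independent symmetric signs $\pm u$ on the cells, with $u^2=1/(8\log m)$. Give each larger square half the sum of the values of its four children, clipped to $[-1,1]$. The value $D$ of $Q$ satisfies (3.1) with $M=2$. All values are symmetric and sub-Gaussian with parameter $u$, so each clipping removes variance at most $Ce^{-1/(4u^2)}=C/m^2$. Hence $\operatorname{Var}D\ge1/(8\log m)-C/m$.

For a rectangle $B$ and $A\subset B$, define the block functional
$$F^B(A)=\inf\{F(A+S):\ \emptyset\ne S\subset\partial B,\ |A|+|S|\equiv0\}.$$
For a general configuration $P$, we write $F^B(P)$ for $F^B(P\cap B)$. Put $\epsilon(t)=(\log\log t)^{-1/2}$.

**Proposition 3.1.** Suppose Assumptions 2.1 and 2.3 hold. Let $P$ be a Poisson process on $Q$ with an integrable intensity function bounded below by $\lambda$. There are $C$ and $t_0$, depending only on $K$, with the following properties.

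(i) Let $t=\lambda/k^2\ge t_0$. If $k\le\exp(t^{1/3})$, or if $k$ is a power of two, then
$$\operatorname{sd}\Big(F^Q(P)-\sum_{B\in\mathcal G_k}F^B(P)\Big)\le C\epsilon(t).$$

(ii) If $\lambda\ge t_0$ and $\pi\in\{0,1\}$, then $\operatorname{Var}\big(F(P)-F^Q(P)\ \big|\ |P|\equiv\pi\big)\le C\epsilon(\lambda)^2$.

The error in (i) depends only on the lower bound $t$ for the expected number of sites per block. We may therefore use blocks whose expected counts stay bounded as $n\to\infty$.

## 4. Main results

**Theorem 4.1 (Asymptotic normality of optimal lengths).** Suppose Assumptions 2.1, 2.2 and 2.3 hold. There are constants $\beta,\sigma\ge0$, depending only on $F$, such that
$$L_n-EL_n\xrightarrow{d}N(0,\sigma_g^2),\qquad \operatorname{Var}L_n\to\sigma_g^2,$$
where
$$\sigma_g^2=\sigma^2+\frac{\beta^2}{4}\left\{1-\Big(\int_Q\sqrt g\Big)^2\right\}.$$
Here $\beta=\lim EL_n/\sqrt n$ for uniform sites, and $\beta>0$ implies $\sigma>0$. In particular, the limit is nondegenerate for the tour, the Steiner tree and the matching.

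Since $\int\sqrt g\le1$, uniform sampling gives the smallest limiting variance. No smoothness of $g$ is required. For tours, we can drop the density altogether, at the price of not identifying the variance.

**Theorem 4.2.** Let $F$ be the tour length and let $\mu$ be any atomless law on $Q$. Then
$$d_{BL}\big(L_n-EL_n,\ N(0,\operatorname{Var}L_n)\big)\to0.$$

In this generality we do not claim that the variance stays away from zero.

## 5. Extensive functionals on $\mathbb Z^2$

Let $(\omega_x)_{x\in\mathbb Z^2}$ be i.i.d. For each finite $\Lambda\subset\mathbb Z^2$, let $\Phi(\Lambda)$ be a square-integrable function of $(\omega_x)_{x\in\Lambda}$. Suppose that this family is translation covariant and that $\Phi(\emptyset)=0$. For a lattice square $b$, let $\partial b$ be the set of endpoints of the edges joining $b$ to its complement.

**Assumption 5.1.** There is a function $h\ge0$ with $Eh(\omega_0)^2<\infty$ such that, for all $\Lambda$ and $b$,
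$$|\Phi(\Lambda)-\Phi(\Lambda\cap b)-\Phi(\Lambda\setminus b)|\le H_b:=\sum_{x\in\partial b}h(\omega_x).$$

**Theorem 5.1.** Let $\Lambda_n=\{1,\dots,n\}^2$. Under Assumption 5.1, $n^{-2}\operatorname{Var}\Phi(\Lambda_n)$ has a finite limit $\sigma_\Phi^2\ge0$, and
$$n^{-1}\{\Phi(\Lambda_n)-E\Phi(\Lambda_n)\}\xrightarrow{d}N(0,\sigma_\Phi^2).$$

**Corollary 5.1.** Theorem 5.1 applies to:

1. the free energy of the Edwards–Anderson model at any positive temperature, and its ground state energy, with free boundary conditions and i.i.d. couplings of finite variance;
2. the number of eigenvalues below any fixed energy of the Anderson Hamiltonian (the adjacency operator plus an arbitrary i.i.d. potential) restricted to $\Lambda_n$.

Criteria for $\sigma_\Phi>0$ are given by Wehr and Aizenman (1990).

## 6. Conclusion

In the plane, a perimeter bound on interactions is enough to approximate an optimal value by a sum of independent blocks. This gives normal limits for tours, matchings, Steiner trees and disordered lattice models, without any information on the optimizers. In dimension $d$, a block of side $\ell$ has boundary of order $\ell^{d-1}$ and fluctuations of order $\ell^{d/2}$. Our proof needs these orders to agree, so the case $d\ge3$ requires a different idea.

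## Appendix A. Proof of Theorem 4.1

We use Proposition 3.1 and the deterministic Lemma C.1, both proved in Appendix C. By Assumption 2.1 and Lemma C.1(a), $0\le F^Q(A)\le C(1+|A|)$ for $A\subset Q$.

**(Step 1) The constants.** Let $P_t$ be a Poisson process on $Q$ of constant intensity $t$. Put
$$\varsigma(t)=\operatorname{sd}F^Q(P_t),\qquad \gamma(t)=t^{-1/2}\operatorname{Cov}(F^Q(P_t),|P_t|).$$
Both functions are continuous on $(0,\infty)$. By scaling and independence, $\sum_{B\in\mathcal G_k}F^B(P_{k^2t})$ has standard deviation $\varsigma(t)$, and its covariance with $|P_{k^2t}|/\sqrt{k^2t}$ is $\gamma(t)$. Hence, for $\varphi\in\{\varsigma,\gamma\}$,
$$|\varphi(k^2t)-\varphi(t)|\le C\epsilon(t)$$
whenever Proposition 3.1(i) applies.

Taking $k$ to be a power of two shows that $\varphi(4^jt)$ converges locally uniformly as $j\to\infty$. The limit $\varphi_\infty$ is continuous, and $|\varphi_\infty(t)-\varphi(t)|\le C\epsilon(t)$ for $t\ge t_0$. Taking any fixed $k$ and replacing $t$ by $4^jt$ gives $\varphi_\infty(k^2t)=\varphi_\infty(t)$. Squares of positive rationals are dense in $(0,\infty)$, so $\varphi_\infty$ is constant.

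We can therefore define $v=\lim_{t\to\infty}\varsigma(t)^2$ and $\beta=2\lim_{t\to\infty}\gamma(t)$. Since $\frac{d}{dt}EF^Q(P_t)=\gamma(t)/\sqrt t$,
$$EF^Q(P_t)/\sqrt t\to\beta. \tag{A.1}$$

**(Step 2) Poisson sampling.** Let $P$ have intensity $ng$. Put $N=|P|$, $Z_n=(N-n)/\sqrt n$ and $Y_n=F^Q(P)-EF^Q(P)$. We show that $\operatorname{Var}Y_n\to v$ and
$$(Y_n,Z_n)\xrightarrow{d}(Y,Z)\sim N\left(0,\begin{pmatrix}v&\alpha\\ \alpha&1\end{pmatrix}\right),\qquad \alpha=\frac\beta2\int\sqrt g. \tag{A.2}$$

Fix a large $T$. Choose a power of two $k=k_n$ with $t_n=n/k^2\in[T,4T)$, and put
$$S_n=\sum_{B\in\mathcal G_k}\{F^B(P)-EF^B(P)\}.$$
Proposition 3.1(i) gives $\|Y_n-S_n\|_2\le C\epsilon(g_0T)$. The vector $(S_n,Z_n)$ is a sum of $k^2$ independent centered vectors with fourth moments at most $C_Tk^{-4}$. By Lyapunov's theorem, its $d_{BL}$-distance from the normal law with the same covariance tends to zero.

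Let $\bar g_k$ be the average of $g$ on each square of $\mathcal G_k$. Rescale a block $B$ to $Q$. The total variation distance between the resulting process and a Poisson process of constant intensity $t_n\bar g_k|_B$ is at most the $L^1$ distance between their intensities. The average of these distances over $B$ is $t_n\|g-\bar g_k\|_1$, which tends to zero. Since the rescaled fourth moments are bounded,
$$\operatorname{Var}S_n=\int\varsigma(t_n\bar g_k)^2+o(1),\qquad \operatorname{Cov}(S_n,Z_n)=\int\gamma(t_n\bar g_k)\sqrt{\bar g_k}+o(1).$$
Letting $n\to\infty$ and then $T\to\infty$ proves the claim.

The limit (A.2) also holds conditionally on $\mathcal E_n=\{N\equiv n\}$. Indeed, $\Pr(\mathcal E_n)\to1/2$, so conditioning multiplies second moments by at most 3 for large $n$. Let $U$ be a union of $k$ blocks. Its contribution to $(S_n,Z_n)$ tends to zero in $L^2$. The conditional probability of $\mathcal E_n$ given $P\setminus U$ is $(1\pm e^{-2n\mu(U)})/2$, which tends to $1/2$ uniformly. So conditioning on $\mathcal E_n$ changes the law of $P\setminus U$ by $o(1)$ in total variation.

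Put $a_n=EF^Q(P)+E[F(P)-F^Q(P)\mid\mathcal E_n]$. Proposition 3.1(ii) now gives
$$(F(P)-a_n,\ Z_n)\xrightarrow{d}(Y,Z)\quad\text{conditionally on }\mathcal E_n. \tag{A.3}$$

**(Step 3) Adding two sites.** We show that, for $0<\delta\le1$, there is a coupling with
$$\Pr\big(|L_{n+2}-L_n|>3K\delta/\sqrt n\big)\le C\delta^{-2}/\sqrt n. \tag{A.4}$$

Divide $Q$ into $q=\lceil\sqrt n/\delta\rceil^2$ equal squares $a$. Add to $X_1,\dots,X_n$ two points drawn independently from $\mu$ conditioned on the square containing $X_n$. By Assumption 2.1(2) and (3), this changes $F$ by at most $3K\delta/\sqrt n$.

After a uniform random permutation, the $n+2$ points have a density $\mathcal U$ with respect to $\mu^{n+2}$. It is the U-statistic with kernel
$$w(x,y,z)=\sum_a\mu(a)^{-2}1\{x,y,z\in a\}.$$
The conditional mean of $w$ given one argument is 1. Its conditional mean given two arguments has second moment $q$, and $Ew^2\le q^2/g_0$. Hoeffding's variance formula gives
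$$\operatorname{Var}\mathcal U\le C(qn^{-2}+q^2n^{-3})\le C\delta^{-4}n^{-1}.$$
The total variation distance from $\mu^{n+2}$ is at most $\operatorname{sd}\mathcal U$, which proves (A.4).

**(Step 4) Fixed sample size.** Let $\eta>0$. By (A.4) with $\delta=1$, we have $d_{BL}(L_{n'},L_n)\le C\eta$ whenever $n'\equiv n$ and $n\le n'\le n+\eta\sqrt n$. Given $N=n'$, the variable $F(P)$ has the law of $L_{n'}$. Conditioning (A.3) on $0\le Z_n\le\eta$ therefore gives
$$\limsup_{n\to\infty}d_{BL}\big(L_n-a_n,\ \operatorname{Law}(Y\mid0\le Z\le\eta)\big)\le C\eta.$$
Letting $\eta\to0$, we obtain
$$L_n-a_n\xrightarrow{d}N(0,v-\alpha^2). \tag{A.5}$$

Next we show that $(L_n-a_n)^2$ is uniformly integrable. By Lemma C.1(a) and (b),
$$L_n-a_n=\sum_{B\in\mathcal G_2}\big\{F^B(\{X_1,\dots,X_n\})-EF^B(P)\big\}+O(1),$$
with a deterministic error bound. Apply Step 2 to a rescaled quadrant $B$; that step does not need the total intensity to be an integer. Then $F^B(P)-EF^B(P)$ converges in law together with its second moment, so its square is uniformly integrable.

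The law of $\{X_1,\dots,X_n\}\cap B$ has a density with respect to the law of $P\cap B$. On configurations of $i$ points, it equals
$$\Pr(|P\setminus B|=n-i)/\Pr(N=n)\le C\mu(Q\setminus B)^{-1/2}\le C.$$
Uniform integrability therefore passes to each of the four terms.

It follows that $EL_n-a_n\to0$ and $\operatorname{Var}L_n\to v-\alpha^2$. This is the stated formula, with $\sigma^2=v-\beta^2/4$. For $g=1$, (A.1) gives $EL_n/\sqrt n\to\beta$.

**(Step 5) Nondegeneracy.** Take $g=1$, and suppose that $\beta>0$ but $\sigma=0$. Then $Y=\beta Z/2$, and $L_n-a_n\to0$ in probability. Choose $\delta\le1$ with $3K\delta/2\le\beta/8$. Then choose $\eta>0$ with $C\delta^{-2}\eta\le1/2$, where $C$ is the constant in (A.4).

Chain at most $\eta\sqrt n/2$ of the couplings (A.4). For each $n'\equiv n$ in $[n,n+\eta\sqrt n]$, this gives $|L_{n'}-L_n|\le\beta\eta/8$ with probability at least $1/2$. Hence
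$$\liminf_{n\to\infty}\Pr\big(F(P)-a_n\le\beta\eta/6\ \big|\ \mathcal E_n,\ \eta/2\le Z_n\le\eta\big)\ge1/2.$$
But $Y\ge\beta\eta/4$ when $Z\ge\eta/2$, so this probability tends to zero by (A.3). This contradiction proves $\sigma>0$. ∎

## Appendix B. Examples

Assumption 2.1 follows from the triangle inequality in all three cases. For matching, $F(A+2c)=F(A)$ holds for every $c$. Indeed, the two copies can be paired at no cost. Conversely, they can be deleted from any pairing by joining their partners to each other, or by leaving a single partner unpaired.

Each functional is at least half the sum of the nearest-neighbour distances, minus $\sqrt2$. For the Steiner tree, use the disjoint discs whose radii are half these distances. Hence $\beta>0$.

It remains to check (2.1), and we may assume that $A$ and $W$ are nonempty. The bound
$$F(A+W)\le F(A)+F(W+|A|c)+2\operatorname{diam}b$$
follows by joining the two optimal structures. For matching with $|A|$ odd, the unpaired point of $A$ takes the place of $c$ in an optimal pairing of $W+c$. For the reverse bound, let $p$ be the perimeter of $b$.

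*Tour.* In an optimal tour of $A+W$, cut every edge from $A$ to $W$ at a point of $\partial b$. This produces paths covering $A$ and paths covering $W$, all ending on $\partial b$. To either family, add $\partial b$ and a second copy of every other arc between consecutive cut points. The result is a connected multigraph with even degrees, so a closed walk traverses it. Thus $F(A)+F(W+|A|c)\le F(A+W)+4p$.

*Steiner tree.* An optimal tree meets $\partial b$. Its part inside $b$ and its part outside $b$ each become connected when $\partial b$ is added. The total extra length is at most $2p$.

*Matching.* In an optimal pairing, cut every edge from $A$ to $W$ at a point of $\partial b$. Pair consecutive cut points along $\partial b$, leaving at most one. This pairs the corresponding points of $A$ with each other, and those of $W$ with each other, at an extra cost of at most $2p$.

At most two points of $A$ remain unpaired. If there are two, pair them. If a cut point is left over, pair its point of $W$ with a copy of $c$. Pair the other copies of $c$ among themselves. A copy remains unpaired exactly when the original pairing left out a point of $A$. We obtain admissible pairings of $A$ and of $W+|A|c$, of total length at most $F(A+W)+2p+2\operatorname{diam}b$.

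## Appendix C. Proofs for Section 3

### C.1. Proof of Theorem 3.1

We may take $M=1$. For $b$ of side $s_i$, write $\Delta_bD=U_b+V_b$, where $U_b$ is $\Delta_bD$ clipped to $[-s_i,s_i]$. At each level, $\sum_bs_i^2=1$ and $\sum_bEV_b^2\le1/m$.

**(Step 1) Choice of scales.** Let $D=\sum_SD_S$ be the orthogonal Hoeffding decomposition, indexed by sets $S$ of cells (Efron and Stein, 1981). Then $\Delta_bD$ is the sum of those $D_S$ for which $S$ contains a cell of $b$. Let $N_i(S)$ be the number of squares of $\mathcal G_{k2^i}$ that contain a cell of $S$. Then
$$I_i:=\sum_{b\in\mathcal G_{k2^i}}E(\Delta_bD)^2=\sum_SN_i(S)\,ED_S^2.$$
Consequently,
$$\operatorname{Var}D\le I_0\le I_1\le\dots\le I_m\le4.$$
We may thus assume that $m$ is large. Put $r=\lfloor\sqrt m\rfloor$. By the pigeonhole principle, some $i\in\{0,r,\dots,(r-1)r\}$ satisfies $I_{i+r}-I_i\le4/r$. From now on, $B$ denotes a square of side $s_i$, and $b\subset B$ a square of side $s_{i+r}$.

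**(Step 2) Linearization.** Let $\omega_b$ denote the variables in $b$, and $\omega_{B^c}$ those outside $B$. Define
$$\Pi_bX=E[X\mid\omega_b,\omega_{B^c}]-E[X\mid\omega_{B^c}].$$
This is the orthogonal projection onto the components with $\emptyset\ne S\cap B\subset b$. For fixed $B$ these projections have orthogonal ranges, and $\Pi_bD=\Pi_b\Delta_bD$.

The difference $\Delta_BD-\sum_{b\subset B}\Pi_bD$ consists of the components for which $S$ meets at least two subsquares $b$ of $B$. A given $S$ does so for at most $N_{i+r}(S)-N_i(S)$ squares $B$. Therefore
$$\sum_BE\Big(\Delta_BD-\sum_{b\subset B}\Pi_bD\Big)^2\le I_{i+r}-I_i\le\frac4r.$$
Put $T_B=\sum_{b\subset B}\Pi_bU_b$ and $R_B=U_B-T_B$. Since
$$R_B=\Big(\Delta_BD-\sum_{b\subset B}\Pi_bD\Big)-V_B+\sum_{b\subset B}\Pi_bV_b,$$
we obtain
$$\sum_BER_B^2\le3\Big(\frac4r+\frac2m\Big)\le\frac{18}r. \tag{C.1}$$

**(Step 3) A Gaussian tail.** Condition on $\omega_{B^c}$. The $4^r$ summands of $T_B$ are then independent and centered. Each is bounded by $2s_{i+r}$ and has variance at most $s_{i+r}^2$. Hence
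$$\tau_B^2:=s_i^{-2}E[T_B^2\mid\omega_{B^c}]\le1.$$
Suppose that $\tau_B^2\ge8/\log r$. By the Berry–Esseen theorem, for large $r$,
$$\Pr(T_B>2s_i\mid\omega_{B^c})\ge\Pr\Big(N(0,1)>\sqrt{\tfrac12\log r}\Big)-C2^{-r}\sqrt{\log r}\ge r^{-1/2}.$$
Since $|U_B|\le s_i$, the event $T_B>2s_i$ forces $|R_B|>s_i$. Thus $E[R_B^2\mid\omega_{B^c}]\ge r^{-1/2}s_i^2$.

Whatever the value of $\tau_B$, it follows that
$$s_i^2\tau_B^2\le\frac{8s_i^2}{\log r}+\sqrt r\,E[R_B^2\mid\omega_{B^c}].$$
Take expectations, sum over $B$, and use (C.1). This gives $\sum_BET_B^2\le8/\log r+18/\sqrt r$. Finally,
$$\operatorname{Var}D\le I_i\le3\sum_BE(T_B^2+R_B^2+V_B^2)\le C/\log m.\qquad∎$$

### C.2. Deterministic estimates

**Lemma C.1.** Under Assumptions 2.1 and 2.3, the following hold with constants depending only on $K$.

(a) If $A\subset B$, then $|F^B(A)-F(A)|\le C\operatorname{diam}B$.

(b) If a rectangle $b$ is cut into rectangles $b_1,b_2$ and $A_j\subset b_j$, then
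$$|F(A_1+A_2)-F(A_1)-F(A_2)|\le C\operatorname{diam}b.$$

(c) Let $b\subset B$ be rectangles. Let $A,A'\subset b$ be nonempty, and let $W\subset B$ avoid the interior of $b$. If $|A|\equiv|A'|$, or if $b$ meets $\partial B$, then
$$|F^B(A+W)-F^B(A'+W)-F(A)+F(A')|\le C\operatorname{diam}b.$$
If $|A|\equiv|A'|$, the same bound holds with $F$ in place of $F^B$.

*Proof.* For (a), apply (2.1) with $b=B$ and $W=S$, and use Assumption 2.1(4).

For (b), take $c$ on the common side and apply (2.1) first to $b_1$, then to $b_2$. The remaining term $F((|A_1|+|A_2|)c)$ vanishes by scaling.

For (c), apply (2.1) with $W+S$ in place of $W$ and take the infimum over $S$. This gives
$$|F^B(A+W)-F(A)-F^B(W+|A|c)|\le K\operatorname{diam}b,\qquad c\in\partial b.$$
By Assumption 2.1(3), the sequences $F(W+jc)$ and $F^B(W+jc)$ have period two for $j\ge1$. This settles the case of equal parities. If $b$ meets $\partial B$, choose $c\in\partial b\cap\partial B$. One copy of $c$ can then be moved into $S$, so $F^B(W+jc)\le F^B(W+(j+1)c)$. A nondecreasing periodic sequence is constant, which settles the other case. ∎

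### C.3. Proof of Proposition 3.1

In Steps 1–3, assume that $k\le\exp(t^{1/3})$. Put $D=F^Q(P)-\sum_{B\in\mathcal G_k}F^B(P)$. By Lemma C.1(a) and (b), $|D|\le Ck^2$ for every configuration with no point on a grid line.

**(Step 1) Nonempty cells with fair parities.** Choose $m$ with $4^m\le\sqrt t<4^{m+1}$, and take the cells to be the squares of $\mathcal G_{k2^m}$. The expected number $\theta$ of sites in any cell is at least $\sqrt t$.

Modify the law independently in each cell. First choose a parity by a fair coin. Then sample the Poisson configuration conditioned to be nonempty and to have that parity. The total variation distance from the original law of the cell is $e^{-\theta}$. The modification therefore changes $\operatorname{Var}D$ by at most
$$Ck^4\cdot k^2\sqrt t\,e^{-\sqrt t}\le C/t.$$
It suffices to work with the modified law.

**(Step 2) Encoding the parities.** Give each cell $a$ four independent variables. Two are configurations $P_a^0$ and $P_a^1$, with the even and odd conditional laws above. The other two are fair bits, placed on the right and top sides of $a$. Together they form $\omega_a$. Sides on the left or bottom boundary of $Q$ carry the bit zero.

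Let $\pi_a$ be the sum modulo 2 of the bits on the four sides of $a$, and place the configuration $P_a^{\pi_a}$ in $a$. The map from bits to $(\pi_a)$ is linear over $\mathbb F_2$. It is onto, because flipping all vertical sides to the right of $a$ in its row changes only $\pi_a$. So the $\pi_a$ are independent fair bits, and we have realized the modified law.

**(Step 3) Differences.** Change the variables $\omega_a$ in a square $b$ of side $s_i$. The configuration changes only in the rectangle $b^+$ obtained by extending $b$ by one layer of cells upward and to the right, within $Q$. We have $\operatorname{diam}b^+\le3s_i$, and the grid $\mathcal G_k$ cuts $b^+$ into at most four rectangles $b^+\cap B$. Each is a union of cells, so each contains sites before and after the change.

Suppose that a piece $b^+\cap B$ does not meet $\partial B$. Then $b^+$ lies in the interior of $B$. Every altered bit is shared by two cells of $b^+$, so the parity of the number of sites in $b^+$ is unchanged. The same reasoning applies with $Q$ in place of $B$.

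Lemma C.1(c) therefore applies in every case. Up to $O(s_i)$, the change in $F^Q(P)$ equals the change in $F(P\cap b^+)$, and the change in $F^B(P)$ equals the change in $F(P\cap b^+\cap B)$. By Lemma C.1(b), these changes cancel in $D$ up to $O(s_i)$. Theorem 3.1 gives
$$\operatorname{Var}D\le C/\log m\le C\epsilon(t)^2.$$

**(Step 4) Proof of (ii).** Repeat Steps 1–3 with $k=1$ and $D=F(P)-F^Q(P)$, which is bounded. Conditioning on the total parity changes the total variation estimate in Step 1 by at most a constant factor.

In Step 2, set all bits on $\partial Q$ to zero, and add $\pi$ to the parity of one fixed cell. Since the grid of cells is connected, $(\pi_a)$ is now uniform among the vectors with sum $\pi$. Every change in Step 3 preserves the parity of $b^+$. So Lemma C.1(c) applies to both $F$ and $F^Q$, and Theorem 3.1 gives (ii).

**(Step 5) Arbitrary powers of two.** Let $k$ be a power of two and put $t_1=t$. Given $t_j<\lambda$, let $k_j$ be the largest power of two with $k_j\le\exp(t_j^{1/3})$ and $k_j^2t_j\le\lambda$. Put $t_{j+1}=k_j^2t_j$. The sequence ends at $\lambda$ and defines nested grids of mesh $\sqrt{t_j/\lambda}$.

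Apply the case already proved inside each square of grid $j+1$, after rescaling. The errors in different squares are independent, and their variances scale with area. Passing from grid $j+1$ to grid $j$ therefore costs at most $C\epsilon(t_j)$ in standard deviation.

Except at the last step, $t_{j+1}\ge\exp(t_j^{1/3})$. If $t_0$ is large, this gives $\epsilon(t_{j+1})\le\epsilon(t_j)/2$. Summing over $j$ proves (i). ∎

## Appendix D. Proofs of the remaining results

### D.1. Proof of Theorem 4.2

We use the following consequence of Talagrand's inequality (McDiarmid, 1998, Section 4). For i.i.d. sites with any law on $Q$, the tour length satisfies
$$\Pr(|L_n-EL_n|>x)\le Ce^{-x^2/C}, \tag{D.1}$$
where $C$ is universal.

The nearest-neighbour distances of any $n+1$ points of $Q$ sum to at most $C\sqrt n$. By exchangeability,
$$E|L_{n+1}-L_n|\le C/\sqrt n. \tag{D.2}$$
Hence $|EL_n-EL_{n'}|\le C|\sqrt n-\sqrt{n'}|$. Together with (D.1), this shows that the tour length of any finite Poisson process in a square of side $s$ has fourth central moment at most $Cs^4$.

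Let $P$ have intensity measure $n\mu$, and use half-open squares so that the grids are nested partitions. Fix $k$ and $m$, and put
$$D=F(P)-\sum_{B\in\mathcal G_k}F(P\cap B).$$
With probability tending to one, every cell of $\mathcal G_{k2^m}$ with positive mass is occupied. Conditionally on this event the cells remain independent, and each grid square is either always empty or always occupied.

For tours, $F(W+jc)$ does not depend on $j\ge1$. So (2.1) shows that changing a square of side $s_i$ changes $D$ by $O(s_i)$. Since $|D|\le Ck^2$, Theorem 3.1 gives $\limsup_n\operatorname{Var}D\le C/\log m$. As $m$ is arbitrary, $\operatorname{Var}D\to0$ for each fixed $k$, and hence also along some $k_n\to\infty$.

Put $Z_n=(|P|-n)/\sqrt n$. The fourth moments of the centered block contributions to $\big(\sum_BF(P\cap B),Z_n\big)$ sum to at most
$$C\big(k_n^{-2}+\max_B\mu(B)+n^{-1}\big).$$
This tends to zero because $\mu$ is atomless. By Lyapunov's theorem, every subsequence has a further subsequence along which $(F(P)-EF(P),Z_n)$ has a centered normal limit.

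The argument for (A.5), with (D.2) in place of (A.4), shows that $L_n-EF(P)$ has a centered normal limit along that subsequence. By (D.1), its mean and variance converge to those of the limit. This proves the theorem. ∎

### D.2. Proof of Theorem 5.1 and Corollary 5.1

Fix $m\ge2$, and put $\ell=4^m$ and $k=\lceil n/\ell\rceil$. Divide $\Lambda_{k\ell}$ into $k^2$ squares $B$ of side $\ell$, and these into cells of side $2^m$. Put
$$D=\Phi(\Lambda_n)-\sum_B\Phi(\Lambda_n\cap B).$$

Let $b\subset B$ be a dyadic square of side $u\ge2^m$. Apply Assumption 5.1 to $\Lambda_n$ and to $\Lambda_n\cap B$. The terms $\Phi(\Lambda_n\cap b)$ cancel, so $D$ is within $2H_b$ of a function of the variables outside $b$. Hence
$$|\Delta_bD|\le2H_b+2E[H_b\mid\omega_{b^c}].$$
Both $EH_b$ and $\operatorname{Var}H_b$ are $O(u)$, so $E(|\Delta_bD|-Cu)_+^2\le Cu$. There are $(k\ell/u)^2$ such squares. Thus $D/(k\ell)$ satisfies (3.1) with a constant $M$ independent of $n$ and $m$, and
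$$\operatorname{Var}D\le C(k\ell)^2/\log m.$$

For fixed $m$, the $O(k)$ incomplete blocks have total variance $o(n^2)$, and the complete blocks are i.i.d. Therefore
$$\limsup_{n\to\infty}\left|\frac{\operatorname{sd}\Phi(\Lambda_n)}n-\frac{\operatorname{sd}\Phi(\Lambda_\ell)}\ell\right|\le\frac C{\sqrt{\log m}}.$$
Letting $m\to\infty$ shows that the normalized variance converges. Applying the classical central limit theorem to the complete blocks, and then letting $m\to\infty$, gives the normal limit.

For the spin glass, let $\omega_x$ consist of the couplings on the edges to the right of and above $x$. Deleting an edge changes the free energy, or the ground state energy, by at most the absolute value of its coupling. For the Anderson model, deleting an edge is a perturbation of rank two, so it changes an eigenvalue count by at most two. Both functionals are additive over disconnected parts, so Assumption 5.1 holds. ∎
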